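\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\Ok{{\mathcal O}}
\def\F{{\mathscr F}}
\def\G{{\mathscr G}}
\def\A{{\mathscr A}}
\def\B{{\mathcal B}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Rationality of Baum-Bott residues in high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
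Let $Z$ be a compact connected component of the singular set of a holomorphic foliation $\F$ of codimension $q$, and let $\Phi$ be a homogeneous symmetric polynomial of degree $\ell$ with rational coefficients. Baum and Bott conjectured that the residue $\res^\Phi(\F;Z)$ is a rational homology class when $\ell>q+1$. On an arbitrary complex manifold, we prove this for all foliations when $\ell>3q$, and for tame foliations when $\ell>2q$. Foliations defined by closed meromorphic forms, or by Lie algebras of vector fields on projective manifolds, are tame. When $\F$ is nondegenerate along $Z$ we compute the residue, in every rank and degree. It then has algebraic coefficients for $\ell>q+1$ and rational coefficients for $\ell>2q$. In both cases the bound $2q$ is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a holomorphic foliation of rank $\kappa$ and codimension $q=n-\kappa$ on a complex manifold $M$ of dimension $n$. By Bott's vanishing theorem, the characteristic classes of degree larger than $q$ of the normal sheaf $N\F$ are concentrated on the singular set $\sing\F$. Baum and Bott, \cite{BB}, made this precise by attaching a residue
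\[
\res^\Phi(\F;Z)\in H_{2n-2\ell}(Z,\C)
\]
to each compact connected component $Z$ of $\sing\F$ and each homogeneous symmetric polynomial $\Phi\in\C[z_1,\ldots,z_n]$ of degree $\ell$ with $q<\ell\leq n$. If $M$ is compact, the residues add up to the Poincar\'e dual of $\Phi(N\F)$.

Suppose that $\Phi$ has rational coefficients. The sum of the residues is then rational, but for $\ell=q+1$ the individual terms can vary continuously with $\F$. Baum and Bott proved that they are rigid for $\ell>q+1$, and their \emph{rationality conjecture} predicts that in this range $\res^\Phi(\F;Z)\in H_{2n-2\ell}(Z,\Q)$. Suwa, \cite{Su1}, obtained rationality for a class of residues of foliations of complete intersection type. Sert\"oz, \cite{Se}, and Brasselet and Suwa, \cite{BS}, studied the conjecture through the Nash modification. For recent work on it, see \cite{Ba,CSe,CSu}.

One difficulty is that residues of degree $\ell>q+1$ are hard to compute. The classical formulas concern rank one, \cite{Bo,BB}, or degree $q+1$ and singular sets of dimension $\kappa-1$, \cite{BB,CL}. Some further residues can be found by perturbation, \cite{BrS}. Kaufmann, L\"ark\"ang and Wulcan, \cite{KLW}, represented all of them by explicit currents.

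\smallskip

The aim of this paper is to prove rationality of the full homology class in high degree, without assuming that $M$ is algebraic or K\"ahler and without restricting the geometry of $Z$. Roughly speaking, we call $\F$ \emph{tame along $Z$} if, up to blow-ups and meromorphic changes of frame near $Z$, the Bott connection is an iterated extension of partial connections without poles. We call it \emph{weakly tame} if each piece may be twisted by a line bundle whose partial connection has arbitrary poles. The precise statement is Definition~\ref{def:tame}.

\begin{thm}\label{thm:main}
Let $\F$ be a holomorphic foliation of codimension $q$ on a complex manifold $M$ of dimension $n$, let $Z$ be a compact connected component of $\sing\F$, and let $\Phi\in\Q[z_1,\ldots,z_n]$ be homogeneous and symmetric of degree $\ell\leq n$. Then $\res^\Phi(\F;Z)\in H_{2n-2\ell}(Z,\Q)$ in each of the following cases:
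\begin{itemize}
\item[(i)] $\ell>3q$;
\item[(ii)] $\ell>2q+1$ and $\F$ is weakly tame along $Z$;
\item[(iii)] $\ell>2q$ and $\F$ is tame along $Z$.
\end{itemize}
\end{thm}

Foliations defined by closed meromorphic forms are tame, and so are those generated by a Lie algebra of vector fields on a projective manifold. Every member of a complete flag of foliations is weakly tame. See Section~\ref{sec:examples}.

Part (i) is the easy one. It follows because a product of two localized classes is rational, which is a relative form of a standard property of the differential characters of Cheeger and Simons, \cite{CS}. The other parts are proved by induction on the codimension. We show that a meromorphic change of frame alters a residue by residues of degree $\ell-1$ on invariant hypersurfaces, where the codimension is $q-1$. The tool is a localized version of Riemann-Roch without denominators, which we prove by deformation to the normal cone as in \cite[Ch.~15]{F}.

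\smallskip

Our second result computes the residue when $\F$ is \emph{nondegenerate} along $Z$, see Definition~\ref{def:nondeg}. In this case $Z$ is a submanifold, of any codimension $c$ with $2\leq c\leq q+1$, and it carries a regular foliation $\F_Z$ of codimension $q'=q+1-c$. The sections of $T\F$ that vanish along $Z$ have linear parts spanned by one invertible endomorphism $A$ of the normal bundle $N_Z$. After passing to a finite unramified cover, $A$ is globally defined and has constant eigenvalues $\lambda_1,\ldots,\lambda_c$. Let $x_i$ be the Chern root of $N_Z$ that belongs to $\lambda_i$, and let $y_1,\ldots,y_{q'}$ be the Chern roots of $N\F_Z$.

\begin{thm}\label{thm:formula}
Assume that $\F$ is nondegenerate along $Z$ and that $A$ is globally defined. Then, for every homogeneous symmetric $\Phi\in\C[z_1,\ldots,z_n]$ of degree $\ell$ with $q<\ell\leq n$,
\begin{equation}\label{eq:formula}
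\res^\Phi(\F;Z)=\left\{\frac{\Phi(\lambda_1+x_1,\ldots,\lambda_c+x_c,y_1,\ldots,y_{q'},0,\ldots,0)}{(\lambda_1+x_1)\cdots(\lambda_c+x_c)}\right\}_{\ell-c}\frown[Z],
\end{equation}
where $\{\,\cdot\,\}_j$ is the component in $H^{2j}(Z,\C)$.
\end{thm}

For $\kappa=1$ this is the residue formula of Bott, \cite{Bo}. For $\ell=c=q+1$ it is the nondegenerate case of \cite[Theorem~3]{BB}.

\begin{cor}\label{cor:arith}
Assume that $\F$ is nondegenerate along $Z$ and that $\Phi$ has rational coefficients.
\begin{itemize}
\item[(i)] If $\ell>q+1$, then $\res^\Phi(\F;Z)\in H_{2n-2\ell}(Z,\overline\Q)$. It vanishes if some $\lambda_i/\lambda_j$ is transcendental.
\item[(ii)] If $\ell>2q$, then $\res^\Phi(\F;Z)\in H_{2n-2\ell}(Z,\Q)$. It vanishes if some $\lambda_i/\lambda_j$ is irrational.
\end{itemize}
\end{cor}

For each $q\geq2$, Example~\ref{ex:sharp} gives a tame nondegenerate foliation with an irrational residue of degree $2q$. Hence $2q$ is the exact bound for these two classes of foliations, and the conjecture cannot hold in its whole original range. We expect rationality for all foliations when $\ell>2q$, but we have not been able to prove it. For arbitrary foliations, the degrees $2q<\ell\leq3q$ are not settled here.

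\smallskip

Section~\ref{sec:prelim} sets up localized characteristic classes and the blow-ups that we use. Section~\ref{sec:BB} relates these classes to Baum-Bott residues and proves Theorem~\ref{thm:main}(i). Section~\ref{sec:gysin} contains the reduction to invariant hypersurfaces, and Section~\ref{sec:tame} completes the proof of Theorem~\ref{thm:main}. Nondegenerate singularities are treated in Section~\ref{sec:nondeg}.

\section{Holomorphic foliations, partial connections and characteristic classes}\label{sec:prelim}

\subsection{Foliated pairs}

A holomorphic foliation $\F$ on $M$ is given by an involutive coherent subsheaf $T\F\subset TM$ with torsion free quotient $N\F$. The set $\sing\F$ where $N\F$ is not locally free has codimension at least $2$.

A \emph{foliated pair} $(Y,K)$ of codimension $p$ consists of a complex manifold $Y$, a compact analytic subset $K$, and a regular holomorphic foliation $\G$ of codimension $p$ on $Y\setminus K$. We allow $Y$ to be disconnected, and then argue on each component. We also allow $K=Y$, in which case $p$ may be any integer $\geq-1$.

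A \emph{$\G$-bundle} is a holomorphic vector bundle on $Y$ with a flat holomorphic partial connection along $\G$ over $Y\setminus K$. Nothing is required of the partial connection at $K$. Locally in $Y\setminus K$, a $\G$-bundle has holomorphic frames that are flat along the leaves.

A morphism or a coherent subsheaf is \emph{horizontal} if it is compatible with the partial connections over $Y\setminus K$. An ideal is \emph{invariant} if it is a horizontal subsheaf of $\Ok_Y$, and a submanifold is invariant if its ideal is. In particular, all submanifolds of $K$ are invariant. If $W$ is a smooth invariant hypersurface, then $\Ok(W)$ is a $\G$-bundle, $(W,W\cap K)$ is a foliated pair of codimension $p-1$, and $\G$-bundles restrict to $W$.

\subsection{Localized characteristic classes}\label{sec:classes}

Let $I$ be the ideal of smooth forms on $Y\setminus K$ generated by the conormal bundle $N^*\G$. Then $I^{p+1}=0$. A connection on a $\G$-bundle is \emph{basic} if it has type $(1,0)$ and extends the partial connection. Equivalently, its matrix in a flat frame consists of smooth sections of $N^*\G$. Thus the curvature of a basic connection and the difference of two basic connections have entries in $I$.

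A smooth connection on $Y$ is \emph{fitted} if it is basic outside some compact set. Fitted connections exist, by a partition of unity.

By a \emph{characteristic polynomial} we mean a homogeneous polynomial $P$ in the Chern classes of finitely many $\G$-bundles, where $c_j$ has degree $j$. Assume that $\ell=\deg P>p$, and choose fitted connections. Outside a compact set, the Chern-Weil form of $P$ lies in $I^\ell=0$. So does the transgression form between two choices of connections. We therefore get a well-defined class
\[
[P]\in H^{2\ell}_c(Y,\C).
\]
We call a class \emph{rational} if it comes from cohomology with coefficients in $\Q$.

Let $0\to E'\to E\to E''\to0$ be a horizontal exact sequence of $\G$-bundles. Using flat frames adapted to $E'$, we find a fitted connection on $E$ that preserves $E'$. Hence we may replace $c(E)$ by $c(E')c(E'')$ inside $[P]$. Similarly, $c(E\otimes L)$ may be expanded in the usual way when $L$ has rank one.

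The class $[P]$ is the image of the corresponding class for any neighborhood of $K$. To prove that it is rational we may thus shrink $Y$ around $K$, and we do so without further mention.

\subsection{Admissible modifications}

An \emph{admissible modification} $\mu\colon Y'\to Y$ is a finite sequence of blow-ups with smooth invariant centers. The sections of $T\G$ are tangent to the centers, so they lift. The lifts are pointwise independent, since their projections are. Hence $(Y',\mu^{-1}(K))$ is again a foliated pair of codimension $p$. Basic connections pull back to basic connections, and so $\mu_*[\mu^*P]=[P]$.

\begin{lma}\label{lma:blowup}
\begin{itemize}
\item[(a)] Given finitely many nonzero invariant coherent ideals, there is an admissible modification on which they become the ideals of divisors supported on a normal crossing divisor with finitely many smooth invariant components.
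\item[(b)] Given a horizontal coherent subsheaf $F$ of a $\G$-bundle $E$, there is an admissible modification on which the saturation of $F$ is a horizontal subbundle.
\item[(c)] Given admissible modifications $\mu_1\colon Y_1\to Y$ and $\mu_2\colon Y_2\to Y$, there is an admissible modification $\mu_3$ of $Y_1$ such that $\mu_1\circ\mu_3$ factors through $\mu_2$.
\end{itemize}
\end{lma}

\begin{proof}
Over a relatively compact open set, a coherent ideal can be principalized by a finite sequence of blow-ups with smooth centers, in a way that commutes with local analytic isomorphisms, \cite{BM,W}. Apply this to the product of the ideals. The local flows of sections of $T\G$ preserve this product, and hence all the centers. This gives (a).

For (b), apply (a) to the first nonzero Fitting ideal of $E/F$. Once this ideal is invertible, the quotient modulo torsion is locally free. For (c), apply (a) successively to the pullbacks of the centers of $\mu_2$.
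\end{proof}

\section{Baum-Bott theory}\label{sec:BB}

\subsection{Baum-Bott residues}

Choose a neighborhood $U$ of $Z$ that deformation retracts onto $Z$, contains no other singular points, and carries a resolution
\begin{equation}\label{eq:resolution}
0\to E_m\to\cdots\to E_0\to N\F\to0
\end{equation}
by real analytic vector bundles. Then $(U,Z)$ is a foliated pair of codimension $q$. Over $U\setminus Z$, the bundle $N\F$ carries the Bott partial connection, which is induced by the Lie bracket.

Equip the $E_k$ with connections, and $N\F|_{U\setminus Z}$ with a basic connection, so that the maps in \eqref{eq:resolution} are parallel outside a compact set. Then the Chern-Weil form of $\Phi$ for the virtual bundle $\sum(-1)^kE_k$ has compact support. Its class in $H^{2\ell}_c(U,\C)\cong H_{2n-2\ell}(Z,\C)$ is $\res^\Phi(\F;Z)$. It does not depend on the choices, \cite[\S\S5--7]{BB}.

By Lemma~\ref{lma:blowup}(a), applied to a Fitting ideal, there is an admissible modification $\pi\colon Y\to U$, biholomorphic over $U\setminus Z$, such that
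\begin{equation}\label{eq:N}
N=\pi^*N\F/\text{torsion}
\end{equation}
is locally free. This is a $\G$-bundle of rank $q$ on the pair $(Y,\pi^{-1}(Z))$. The next proposition is a version of the comparison with the Nash residue in \cite{Se,BS}.

\begin{prop}\label{prop:nash}
If $\Phi$ has rational coefficients and $\ell>q$, then $\res^\Phi(\F;Z)-\pi_*[\Phi(N)]$ is rational.
\end{prop}

\begin{proof}
We first make a general observation. Consider two collections of smooth bundles with connections on $Y$ that are isomorphic, with their connections, outside a compact set. Let $\alpha_0$ and $\alpha_1$ be their Chern-Weil forms for the same rational polynomial. Then the class of $\alpha_1-\alpha_0$ in $H^\bullet_c(Y,\C)$ is rational.

To see this, take a compact domain $\Omega$ with smooth boundary whose interior contains the compact set, and let $\Omega\cup\Omega'$ be its double. Pull back the collection giving $\alpha_0$ by a smooth folding map. Form a second collection on the double by replacing it, over the compact set in $\Omega$, with the collection giving $\alpha_1$. The difference of the two Chern-Weil forms on the double is $\alpha_1-\alpha_0$, extended by zero, so this form has a rational class there. Since $\Omega'$ is a retract of the double, the map $H^\bullet(\Omega\cup\Omega',\Omega')\to H^\bullet(\Omega\cup\Omega')$ is injective. It is defined over $\Q$, and the observation follows.

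Now pull back \eqref{eq:resolution} to $Y$ and split it smoothly outside a compact set. There the connections are block triangular. Cutting off the off-diagonal blocks does not change the Chern forms. After doing so we have $E_{\rm even}\cong E_{\rm odd}\oplus N$, with connections, outside a compact set. Apply the observation to the virtual bundles $E_{\rm even}-E_{\rm odd}$ and $(E_{\rm odd}\oplus N)-E_{\rm odd}$, and push forward by $\pi$.
\end{proof}

\subsection{Products of localized classes}

\begin{lma}\label{lma:product}
Let $P_1$ and $P_2$ be characteristic polynomials with rational coefficients on a foliated pair of codimension $p$, both of degree larger than $p$. Then $[P_1P_2]$ is rational.
\end{lma}

\begin{proof}
Let $a=[P_1]$ and $b=[P_2]$, so that $[P_1P_2]=ab$. Their images in $H^\bullet(Y,\C)$ are polynomials in Chern classes, and thus rational. Apply a $\Q$-linear retraction $\C\to\Q$ to the coefficients of $a$ and $b$. This gives rational classes $a_0,b_0\in H_c^\bullet(Y,\C)$ with the same images as $a$ and $b$.

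A product of two compactly supported classes does not change if one factor is replaced by another with the same image in $H^\bullet(Y,\C)$. Hence $ab=ab_0=a_0b_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
By Proposition~\ref{prop:nash}, it suffices to treat a monomial of degree $\ell>3q$ in $c_1(N),\ldots,c_q(N)$. Multiply its factors one at a time until the degree first exceeds $q$. The partial product has degree at most $2q$, so the remaining factors also have total degree larger than $q$. Now apply Lemma~\ref{lma:product}.
\end{proof}

\section{Residues along invariant hypersurfaces}\label{sec:gysin}

Throughout this section $(Y,K)$ is a foliated pair of codimension $p$. For a smooth hypersurface $W$, we write $\iota_*$ for the Gysin map $H_c^\bullet(W)\to H_c^{\bullet+2}(Y)$. It preserves rational classes.

\begin{lma}\label{lma:PL}
Let $L$ be a $\G$-bundle of rank one with a flat meromorphic section $s$. Assume that the divisor of $s$ is a finite sum $\sum m_iW_i$, where the $W_i$ are smooth. If $P$ is a characteristic polynomial with $\deg P\geq p$, then
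\[
[c_1(L)P]=\sum m_i\,\iota_*[P|_{W_i}].
\]
\end{lma}

\begin{proof}
In a flat frame $s$ is constant along the leaves, so the $W_i$ are invariant. The right hand side is thus defined, because $\deg P>p-1$.

Choose fitted connections, and denote Chern-Weil forms by the same letters as the polynomials. Write $Ds=\theta s$. The form $\theta$ is locally integrable, and by the Poincar\'e-Lelong formula
\[
d\Big(\frac{i}{2\pi}\,\theta\wedge P\Big)=c_1(L)\wedge P-\sum m_i\,\delta_{W_i}\wedge P,
\]
where $\delta_{W_i}$ is the current of integration. Outside a compact set, $\theta$ has type $(1,0)$ and vanishes on $T\G$. There $\theta\wedge P$ lies in $I^{p+1}=0$ almost everywhere. Hence this current has compact support, and the lemma follows.
\end{proof}

Let $W$ be a smooth invariant hypersurface. A horizontal inclusion $E'\subset E$ of $\G$-bundles is an \emph{elementary modification} along $W$ if $E/E'$ is a vector bundle $G$ on $W$. We then let $H$ be the kernel of $E|_W\to G$.

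\begin{prop}\label{prop:elementary}
Let $P(E)$ be a characteristic polynomial of degree $\ell>p$, with rational coefficients, in $E$ and some other $\G$-bundles. Let $P(E')$ be obtained by replacing $E$ with $E'$. Then
\[
[P(E)]-[P(E')]=\iota_*[Q],
\]
where $Q$ is a characteristic polynomial on $W$ of degree $\ell-1$, with rational coefficients, in $G$, $H$, $\Ok(W)|_W$ and the restrictions of the other bundles.
\end{prop}

\begin{proof}
Equip $Y\times\P^1$ with the foliation $\G$ on each slice $Y\times\{t\}$. Let $\widetilde Y$ be the blow-up of the invariant submanifold $W\times\{0\}$, and let $\rho\colon\widetilde Y\to Y$ be the projection. Then $(\widetilde Y,\rho^{-1}(K))$ is a foliated pair of codimension $p+1$. The function $t$ is constant along the leaves. Its divisor is $Y_0+D-Y_\infty$, where $Y_0$ and $Y_\infty$ are copies of $Y$ and the exceptional divisor $D$ is a $\P^1$-bundle over $W$. The hypersurfaces $Y_0$ and $D$ meet transversally along a section of this bundle.

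Let $\widetilde E$ be the kernel of $\rho^*E\to(\rho|_D)^*G$. It is a horizontal locally free subsheaf, which restricts to $E$ on $Y_\infty$ and to $E'$ on $Y_0$. On $D$ there is a horizontal exact sequence
\begin{equation}\label{eq:onD}
0\to\rho^*G\otimes\Ok(-D)|_D\to\widetilde E|_D\to\rho^*H\to0.
\end{equation}
Apply Lemma~\ref{lma:PL} to the section $t$ of the trivial bundle, whose Chern form can be taken to be zero. This is allowed since $\ell\geq p+1$. Pushing forward by $\rho$, we get
\[
[P(E)]-[P(E')]=\rho_*[P(\widetilde E)|_D].
\]

By \eqref{eq:onD}, we may write
\[
P(\widetilde E)|_D=\rho^*P_0+c_1(\Ok(-D))P_1,
\]
where $P_0$ is a characteristic polynomial on $W$ and $P_1$ is a polynomial in $c_1(\Ok(-D))$ and classes pulled back from $W$. The first term is represented by the pullback of a compactly supported form on $W$, so $\rho_*$ annihilates it.

For the second term, note that $\Ok(-D)|_D\cong\Ok(Y_0)|_D$ has a flat section with divisor $Y_0\cap D\cong W$. Its restriction to this divisor is $\Ok(-W)|_W$. The pair $D$ has codimension $p$, and $\deg P_1=\ell-1\geq p$. Lemma~\ref{lma:PL} on $D$ now gives the result, with $Q=P_1|_{Y_0\cap D}$.
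\end{proof}

\section{Tame bundles}\label{sec:tame}

\subsection{Definition and first properties}

A $\G$-bundle is \emph{regular} if it has a smooth connection on $Y$ that is basic on all of $Y\setminus K$. Two $\G$-bundles $E$ and $E'$ are \emph{equivalent} if there is a meromorphic section of $\Hom(E,E')$ on $Y$ that is horizontal and generically invertible.

\begin{df}\label{def:tame}
A $\G$-bundle is \emph{weakly tame} if, on some admissible modification, it has a filtration by horizontal subbundles whose successive quotients are equivalent to bundles $R_j\otimes L_j$. Here the $R_j$ are regular and the $L_j$ are arbitrary $\G$-bundles of rank one. It is \emph{tame} if the $L_j$ can be taken to be trivial.

The foliation $\F$ is \emph{(weakly) tame along $Z$} if the bundle $N$ in \eqref{eq:N} is (weakly) tame.
\end{df}

By Lemma~\ref{lma:blowup}(b), it is enough to exhibit a filtration by horizontal coherent subsheaves. By Lemma~\ref{lma:blowup}(c), the definition does not depend on $\pi$, and finitely many weakly tame bundles have such filtrations on a common modification.

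\begin{lma}\label{lma:regular}
Regularity is preserved by admissible modifications, by restriction to smooth invariant hypersurfaces, and by passing to duals, horizontal subbundles and quotients.
\end{lma}

\begin{proof}
Only the last two need comment. Let $R'\subset R$ be a horizontal subbundle, and compose the connection of $R$ with a smooth projection $R\to R'$. Since $R'$ is holomorphic and horizontal, the resulting connection on $R'$ is basic on $Y\setminus K$. Quotients follow by duality.
\end{proof}

\begin{lma}\label{lma:restrict}
Assume that $E$ is equivalent to $R\otimes L$, where $R$ is regular and $L$ has rank one. Let $W$ be a connected smooth invariant hypersurface. Then all horizontal subbundles and quotient bundles of $E|_W$ are weakly tame.
\end{lma}

\begin{proof}
Use the equivalence to identify the meromorphic sections of $E$ and $R\otimes L$. For $a\in\Z$, consider the horizontal coherent sheaf
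\[
C_a=E\cap\big(R\otimes L(-aW)\big),
\]
and let $F_a$ be its image in $E|_W$. The $F_a$ decrease with $a$. At a generic point of $W$ they equal $E|_W$ for $a\ll0$ and vanish for $a\gg0$. The sheaf $F_a/F_{a+1}$ is a quotient of $C_a/C_{a+1}$, which embeds horizontally in $(R\otimes L(-aW))|_W$.

Hence any horizontal subbundle or quotient of $E|_W$ has a finite horizontal filtration whose graded pieces are, generically, subquotients of $R|_W$ twisted by line bundles. By Lemma~\ref{lma:blowup}(b), all the subsheaves involved saturate to subbundles on an admissible modification of $W$. The subquotients of $R|_W$ are then regular, by Lemma~\ref{lma:regular}.
\end{proof}

\subsection{Rationality}

In view of Proposition~\ref{prop:nash}, parts (ii) and (iii) of Theorem~\ref{thm:main} follow from the next result, applied to $\Phi(N)$.

\begin{thm}\label{thm:tame}
Let $P$ be a characteristic polynomial with rational coefficients on a foliated pair of codimension $p$. Then $[P]$ is rational if
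\begin{itemize}
\item[(a)] all bundles in $P$ are weakly tame and $\deg P\geq2p+2$, or
\item[(b)] all bundles in $P$ are tame and $\deg P\geq2p+1$.
\end{itemize}
\end{thm}

\begin{proof}
On a component of $Y$ contained in $K$, the class $[P]$ is an ordinary characteristic class, and so it is rational. In particular, (a) holds for $p=-1$. We let $p\geq0$, assume (a) in codimension $p-1$, and assume that $Y\setminus K$ is dense in $Y$.

Pass to an admissible modification and replace each bundle by its graded pieces, cf.\ Section~\ref{sec:classes}. Each bundle $E$ in $P$ is then equivalent to some $R\otimes L$, with $L$ trivial in case (b). We claim that replacing $E$ by $R\otimes L$ changes $[P]$ by a rational class.

Let $\phi$ be the equivalence. In flat frames its entries are constant along the leaves, so its ideal of denominators is invariant. By Lemma~\ref{lma:blowup}(a), we may assume that this ideal is $\Ok(-B)$ for a divisor $B$. Then $\phi$ embeds $E$ in $E''=R\otimes L(B)$. The ideals generated by the minors of $\phi\colon E\to E''$ of each given size are invariant as well. We may assume that they are invertible, and that they and $B$ are supported on a normal crossing divisor $S$ with smooth invariant components.

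Near any point, some entry of $\phi$ now divides all the others. Clearing its row and its column, and repeating, we make $\phi$ diagonal in local holomorphic frames. Thus both inclusions $E\subset E''$ and $R\otimes L\subset E''$ are locally diagonal.

For an effective divisor $\Delta$ supported on $S$, put $E_\Delta=E''\cap E(\Delta)$. In the diagonal frames we see that:
\begin{itemize}
\item $E_\Delta$ is locally free;
\item $E_\Delta=E$ for $\Delta=0$, and $E_\Delta=E''$ for large $\Delta$;
\item $E_\Delta\subset E_{\Delta+W}$ is an elementary modification for each component $W$ of $S$.
\end{itemize}
The same applies to $R\otimes L\subset E''$. So $E$ and $R\otimes L$ are joined by finitely many elementary modifications, through bundles that are all equivalent to $R\otimes L$.

By Proposition~\ref{prop:elementary}, each step changes $[P]$ by a class $\pm\iota_*[Q]$ coming from a pair of codimension $p-1$. In both cases (a) and (b) we have
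\[
\deg Q=\deg P-1\geq2(p-1)+2.
\]
By Lemma~\ref{lma:restrict}, the bundles in $Q$ are weakly tame; for the line bundle $\Ok(W)|_W$ this is automatic. Hence $[Q]$ is rational by the induction hypothesis, and the claim follows.

We may thus assume that $P$ is a monomial $P_0\,c_1(L_1)\cdots c_1(L_k)$, where $P_0$ involves only regular bundles. If $\deg P_0>p$, then the Chern-Weil form of $P_0$ can be chosen to vanish on $Y\setminus K$, and therefore on $Y$. In that case $[P]=0$. This settles (b), where $k=0$.

If instead $\deg P_0\leq p$, multiply $P_0$ by factors $c_1(L_i)$ until the degree is exactly $p+1$. In case (a) the remaining factors have degree at least $p+1$, so $[P]$ is rational by Lemma~\ref{lma:product}.
\end{proof}

\subsection{Examples}\label{sec:examples}

\begin{ex}
Assume that, on some admissible modification, the foliation is defined by a locally free sheaf of meromorphic $1$-forms of rank $q$ that is locally generated by closed forms. Closed forms that vanish on the leaves are flat for the Bott connection. The transition matrices between closed frames are therefore constant along the leaves. Patching the trivial connections of these frames shows that the sheaf is a regular bundle. It is equivalent to $N^*$, so $\F$ is tame.

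This covers foliations with $q$ independent meromorphic first integrals near $Z$, and more generally those defined near $Z$ by $q$ closed meromorphic forms. It also covers subbundles of $\Omega^1(\log S)$ that are locally generated by closed forms, where $S$ is a normal crossing divisor.
\end{ex}

\begin{ex}
Let $M$ be projective and let $\F$ be generically spanned by a Lie algebra $\mathfrak g$ of holomorphic vector fields. Let $G\subset\operatorname{Aut}^0(M)$ be the Zariski closure of the corresponding connected subgroup. Since $G$ normalizes $\mathfrak g$, the vector fields of $G$ give flat sections of $N\F$. They span a horizontal subsheaf with a flat meromorphic frame.

The quotient is generically the normal bundle of the $G$-orbits. By Rosenlicht's theorem, \cite{R}, its dual is generically spanned by differentials of rational $G$-invariant functions, and these are flat too. Hence $\F$ is tame along every component of $\sing\F$.
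\end{ex}

\begin{ex}
Assume that near $Z$ there are foliations $\F=\F_q\subset\F_{q-1}\subset\cdots\subset\F_1$, where $\F_j$ has codimension $j$. The subsheaves $T\F_j/T\F$ of $N\F$ are horizontal and have successive quotients of rank one. Hence $\F$ is weakly tame.
\end{ex}

\section{Baum-Bott residues of nondegenerate singularities}\label{sec:nondeg}

Assume that $Z$ is a submanifold of codimension $c$ and that $T\F$ is locally free near $Z$. The sections of $T\F$ are tangent to $Z$, because their flows preserve $\sing\F$. Thus $\A=T\F|_Z$ is a Lie algebroid on $Z$, and it acts on $N_Z$ through the Lie bracket. Elements of the kernel of $\A\to TZ$ act by endomorphisms; up to sign, these are their normal linear parts.

\begin{df}\label{def:nondeg}
In this situation, $\F$ is \emph{nondegenerate along $Z$} if the kernel of $\A\to TZ$ is a line subbundle $\mathfrak h$ whose nonzero elements act invertibly on $N_Z$.
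\end{df}

The image of $\A$ in $TZ$ is then a regular foliation $\F_Z$ of codimension $q'=q+1-c$. The determinant of the action trivializes $\mathfrak h^{\otimes c}$. After passing to a finite unramified cover of $U$, we may therefore assume that $\mathfrak h$ has a global frame $u$. The residue pushes forward from the cover to a nonzero integer multiple of $\res^\Phi(\F;Z)$, so this does not affect Corollary~\ref{cor:arith}.

Let $A$ be the action of $u$. Since $Z$ is compact, the eigenvalues of $A$ are constant. For a local section $a$ of $\A$ we have $[a,u]=fu$ for some function $f$, and
\[
cf=\tr(A^{-1}[a,A])=a(\log\det A)=0.
\]
So $u$ is central, and $\A$ preserves the generalized eigenbundles of $A$. In \eqref{eq:formula}, the $x_i$ are the Chern roots of these bundles. Write $N_{\lambda_i}$ for the one with eigenvalue $\lambda_i$.

\subsection{The linear model}

Let $\tau\colon T\to Z$ be the total space of $N_Z$. The action of $\A$ defines linear vector fields on $T$, and hence a map $\tau^*\A\to TT$. By nondegeneracy this map is injective outside $Z$. It defines a foliation $\G$, and $(T,Z)$ is a foliated pair of codimension $q$.

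The bundles $\tau^*N_{\lambda_i}$, $\tau^*N_Z$ and $\tau^*N\F_Z$ are $\G$-bundles. The vector field $X$ of $u$ is a section of $\tau^*N_Z$ that vanishes transversally along $Z$. It is flat because $u$ is central. On $T\setminus Z$ there is a horizontal exact sequence
\begin{equation}\label{eq:linear}
0\to\tau^*N_Z/\Ok X\to N\G\to\tau^*N\F_Z\to0.
\end{equation}

\begin{lma}\label{lma:linear}
We have $\res^\Phi(\F;Z)=[\Phi(\tau^*N_Z\oplus\tau^*N\F_Z)]$ in $H^{2\ell}_c(T,\C)\cong H_{2n-2\ell}(Z,\C)$.
\end{lma}

\begin{proof}
We first use the continuity of residues, cf.\ \cite{BrS}. Let $\mathcal M\to\C$ be the deformation of $U$ to the normal bundle of $Z$. Its fiber $\mathcal M_s$ is $U$ for $s\neq0$ and $T$ for $s=0$. Vector fields tangent to $Z$ lift to $\mathcal M$. So the pullback of $T\F$ maps to $T_{\mathcal M/\C}$, injectively outside $Z\times\C$. On the fibers, this map defines $\F$ for $s\neq0$ and $\G$ for $s=0$.

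Choose a basic connection on the cokernel. Choose connections on the two bundles that are compatible with it outside a closed neighborhood of $Z\times\C$ which is proper over $\C$. On each fiber we obtain a compactly supported form $r_s$ that represents the residue there. For a closed form $\eta$ on $U$, pulled back to $\mathcal M$, the integral $\int_{\mathcal M_s}r_s\wedge\eta$ is continuous in $s$ and constant for $s\neq0$. Hence $\res^\Phi(\F;Z)=\res^\Phi(\G;Z)$.

Next, split $\A\to T\F_Z$ smoothly. The resolution $\tau^*\A\to TT$ then becomes a smooth direct sum of three complexes:
\[
\Ok\xrightarrow{X}\tau^*N_Z,\qquad \tau^*T\F_Z\xrightarrow{\ =\ }\tau^*T\F_Z,\qquad 0\to\tau^*N\F_Z.
\]
Give $\Ok$ the trivial connection, and give $\tau^*N_Z$ a fitted connection for which $X$ is parallel outside a compact set. Give both copies of $\tau^*T\F_Z$ the same connection, and give $\tau^*N\F_Z$ a basic one.

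By \eqref{eq:linear}, the induced connection on $N\G$ becomes basic after we add a suitable form with values in $\Hom(\tau^*N\F_Z,\tau^*N_Z/\Ok X)$. Lift this form to $TT$ and cut it off near $Z$. The resulting connections compute $\res^\Phi(\G;Z)$. The added term is strictly triangular, so it does not change the Chern forms.
\end{proof}

Set
\[
\xi=\frac{c_1(N_{\lambda_1})}{\lambda_1\operatorname{rank}N_{\lambda_1}},\qquad b_i=x_i-\lambda_i\xi.
\]
We call a polynomial in $(b,y)$ \emph{block symmetric} if it is symmetric in the $y_j$ and in each group of $b_i$ with a common eigenvalue. Such a polynomial defines a class on $Z$, and also a characteristic polynomial on $T$.

\begin{lma}\label{lma:vanish}
Let $F(b,y)$ be block symmetric and homogeneous of degree larger than $q'$. Then $F=0$ in $H^\bullet(Z,\C)$. Moreover $[\xi^aF]=0$ on $T$ whenever $a+\deg F>q$.
\end{lma}

\begin{proof}
The subsheaves $\ker(A-\lambda_i)^j$ are preserved by $\A$. As in Lemma~\ref{lma:blowup}(b), they saturate to subbundles after blow-ups of $Z$ with $\F_Z$-invariant centers. These blow-ups induce an admissible modification of $T$, and pullback by them is injective on $H^\bullet(Z,\C)$. Passing to graded pieces, we may thus replace the eigenbundles by bundles $G$ with an $\A$-action on which $A$ is a scalar $\lambda_G$.

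Split $\A\to T\F_Z$ smoothly. The action of the complement of $\mathfrak h$ extends to a $(1,0)$-connection $D_G$ on $G$. Let $\theta$ be a smooth $(1,0)$-form on $T$ which, outside a compact set, vanishes on the vector fields of the complement and satisfies $\theta(X)=1$. Then $\tau^*D_G+\lambda_G\theta$ is a fitted connection on $\tau^*G$.

Let $\Theta_G$ be $i/2\pi$ times its curvature, and let $\Xi$ be the resulting form for $\xi$. In $\Theta_G-\lambda_G\Xi\cdot{\rm Id}$ the terms with $d\theta$ cancel, so this matrix of forms is pulled back from $Z$. Outside a compact set its entries lie in $I$. Since $T\G$ maps onto $T\F_Z$, they lie in the ideal $I_Z$ generated by $N^*\F_Z$. The curvature of a basic connection on $N\F_Z$ also has entries in $I_Z$.

The Chern-Weil form of $F$ is therefore the pullback of a form in $I_Z^{q'+1}=0$. Both statements follow.
\end{proof}

\subsection{The residue formula}

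\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Put $d=\ell-c$, and note that $d\geq q'$. The function
\[
\Psi(z,w)=\frac{\Phi(z,w,0)}{z_1\cdots z_c}
\]
is homogeneous of degree $d$. Let $\Psi(\lambda+b,y)=\sum_j\Psi_j(b,y)$ be its Taylor expansion, where $\Psi_j$ is block symmetric of degree $j$. Set
\begin{equation}\label{eq:Q}
Q=\sum_{j=0}^{q'}\xi^{d-j}\Psi_j(b,y).
\end{equation}
Regard $\xi$, $b$ and $y$ as independent variables, with $x=\lambda\xi+b$. By Taylor's formula and homogeneity,
\[
\Phi(x,y,0)=x_1\cdots x_c\,Q+R,
\]
where $R$ is a sum of terms $\xi^aF(b,y)$ with $F$ block symmetric of degree larger than $q'$. By Lemmas~\ref{lma:linear} and \ref{lma:vanish},
\[
\res^\Phi(\F;Z)=[c_c(\tau^*N_Z)\,Q].
\]

To evaluate this class, use on the factor $\tau^*N_Z$ a fitted connection for which $X$ is parallel outside a compact set. Its top Chern form has compact support and represents the localization of $c_c$ by the section $X$, cf.\ \cite{Su2}. This is the Thom class of $N_Z$. Hence $\res^\Phi(\F;Z)=Q\frown[Z]$.

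Finally, homogeneity gives
\[
\Psi(\lambda+x,y)=\Psi\big((1+\xi)\lambda+b,y\big)=\sum_j(1+\xi)^{d-j}\Psi_j(b,y)
\]
in $H^\bullet(Z,\C)$. The terms with $j>q'$ vanish by Lemma~\ref{lma:vanish}. The component of degree $d$ of the others is $Q$, which proves \eqref{eq:formula}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arith}]
Scale $u$ so that $\lambda_1=1$; then $\xi$ is rational. By \eqref{eq:formula}, the residue has coefficients in $\Q(\lambda_2,\ldots,\lambda_c)$. It is therefore enough to prove the two vanishing statements.

Let $\B_j\subset H^{2j}(Z,\C)$ be the space of classes of block symmetric polynomials of degree $j$. By Lemma~\ref{lma:vanish}, $\B_j=0$ for $j>q'$. By \eqref{eq:Q}, $Q\in\sum_j\xi^{d-j}\B_j$. We may assume that the eigenvalue that is irrational, or transcendental, is $\lambda_2$. Let
\[
\beta=\frac{c_1(N_{\lambda_2})}{\operatorname{rank}N_{\lambda_2}}-\lambda_2\xi\in\B_1.
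\]

For (ii), choose a field automorphism $\sigma$ of $\C$ with $\sigma\lambda_2\neq\lambda_2$. It acts as a ring automorphism on $H^\bullet(Z,\Q)\otimes\C$, so $(\sigma\beta)^{q'+1}=0$. Since $\sigma\beta-\beta=(\lambda_2-\sigma\lambda_2)\xi$, the class $\xi$ is a linear combination of $\beta$ and $\sigma\beta$. Thus
\[
Q\in\sum_{a\leq q'}(\sigma\beta)^a\B_{d-a},
\]
and this space is zero if $d>2q'$. When $\ell>2q$ we have $d\geq2q+1-c=2q'+c-1>2q'$, as required.

For (i), choose a derivation $\delta$ of $\C$ with $\delta\lambda_2=1$, and let it act on the coefficients of $H^\bullet(Z,\Q)\otimes\C$. For a block symmetric $F$ we have
\[
\delta\big(F(b,y)\big)=F^\delta(b,y)-\xi\,(\partial F)(b,y),\qquad \partial=\sum_i\delta(\lambda_i)\frac{\partial}{\partial b_i},
\]
where $F^\delta$ is obtained by applying $\delta$ to the coefficients of $F$.

The operator $\partial$ is a locally nilpotent derivation of the ring of block symmetric polynomials. It takes the value $1$ on the mean of the $b_i$ belonging to $\lambda_2$, and so it is surjective. Hence, if $\xi^a\B_j=0$ with $j\geq1$, then applying $\delta$ gives $\xi^{a+1}\B_{j-1}=0$. Starting from $\B_j=0$ for $j>q'$, we find that $\xi^a\B_j=0$ whenever $a+j>q'$. When $\ell>q+1$ we have $d>q'$, so $Q=0$.
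\end{proof}

\begin{ex}\label{ex:sharp}
Let $q\geq2$, $k=q-1$, and $Z=(\C/(\Z+i\Z))^{2k}$. An integral symmetric matrix $H$ of size $2k$ determines a Hermitian line bundle on $Z$ with Chern form $\frac i2\sum H_{ab}\,dz_a\wedge d\bar z_b$. Let $L_1$ correspond to the direct sum of $k$ copies of $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$, and let $L_2$ correspond to the identity matrix. The first matrix has eigenvalues $\pm\sqrt2$, so the Chern forms are
\[
x_1=\sqrt2(\omega_+-\omega_-),\qquad x_2=\omega_++\omega_-,
\]
where $\omega_\pm$ are semipositive of rank $k$ and $\int_Z\omega_+^k\omega_-^k=(k!)^2$.

On the total space of $L_1\oplus L_2$, with fiber coordinates $w_1,w_2$, consider the vector fields
\[
\sqrt2\,w_1\frac{\partial}{\partial w_1}+w_2\frac{\partial}{\partial w_2},\qquad
v-\big(\theta_1(v)-\sqrt2\,\theta_2(v)\big)w_1\frac{\partial}{\partial w_1}.
\]
Here $\theta_j$ is the local form of the Chern connection of $L_j$, and $v$ runs through the constant vector fields in the kernel of $\omega_-$. The function $\theta_1(v)-\sqrt2\,\theta_2(v)$ is holomorphic, because $x_1-\sqrt2x_2=-2\sqrt2\,\omega_-$. The vector fields commute, because $\partial\theta_j=0$. Their span is also the span of the first field and the horizontal lifts of the $v$, so it is globally defined.

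We obtain a foliation $\F$ of codimension $q$ on a manifold of dimension $2q$. It is nondegenerate along $Z$, with $\lambda=(\sqrt2,1)$ and $N\F_Z$ trivial. It is also tame. Indeed, in \eqref{eq:linear} the quotient is regular, and the subbundle is $\tau^*(L_1\otimes L_2)$, which has the flat section $w_1w_2$.

Take $\Phi=\sum z_i^{2q}$, and put $f(z)=z^{2k+1}+z^{-1}$. Then $\Psi=z_2^{2k}f(z_1/z_2)$, and \eqref{eq:formula} gives
\begin{align*}
\res^\Phi(\F;Z)&=(k!)^2\sum_{j=0}^k\binom{2k-j}{k}(-2\sqrt2)^j\frac{f^{(j)}(\sqrt2)}{j!}\\
&=(k!)^2(-1)^k(2\sqrt2)^{2k+1}\Res_{z=\sqrt2}\frac{f(z)\,dz}{(z^2-2)^{k+1}}.
\end{align*}
The last form is invariant under $z\mapsto-z$, so its residues at $\pm\sqrt2$ agree. Its residues at $0$ and $\infty$ are $(-2)^{-q}$ and $-1$. Therefore
\[
\res^\Phi(\F;Z)=(k!)^2(-8)^k\big(1-(-2)^{-q}\big)\sqrt2,
\]
which is irrational.
\end{ex}

\end{document}
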